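# Level-aspect subconvexity for GL(2)×GL(2) by amplifying the dual moment

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $f$ be a newform of arbitrary level $q$ and arbitrary nebentypus, and let $g$ be a fixed Hecke cusp form for $\mathrm{SL}_2(\mathbb Z)$. We prove that $L(\frac12,f\otimes g)\ll q^{1/2-1/33}$ and $L(\frac12,f)\ll q^{1/4-1/78}$. The best previous savings were $1/60$ and $1/120$.

## 1. Introduction

Let $f$ be a cuspidal newform of level $q$ and nebentypus $\chi \bmod q$. It may be a Maass form or holomorphic of any weight $\ge 1$, and its weight or Laplace eigenvalue stays bounded. Let $g$ be a fixed Hecke eigenform for $\mathrm{SL}_2(\mathbb Z)$. It is either a cusp form or the Eisenstein series with $\lambda_g(n)=\tau(n)$, for which $L(s,f\otimes g)=L(s,f)^2$. We consider bounds
$$L(\tfrac12,f\otimes g)\ll q^{1/2-\delta+\varepsilon}.\tag{1.1}$$
Known exponents valid for every nebentypus include the following.

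| $\delta$ | Source |
|---|---|
| $1/2648$ | Harcos–Michel [HM] |
| $1/524$ | Aggarwal–Kumar–Kwan–Leung–Li–Young [A+], $q$ prime |
| $1/64$ | Humphries–Yang [HY], $g$ cuspidal |
| $1/60$ | Yang [Ya], $g$ cuspidal or Eisenstein |

To our knowledge $1/60$ is the current record. For Eisenstein $g$, Blomer–Khan [BK2] had obtained $1/64$ for prime $q$ and even primitive $\chi$, and Yang obtains $1/40$ for quadratic $\chi$.

Throughout, $\theta=7/64$.

**Theorem 1.** *If $g$ is cuspidal, then for all $q$ and $\chi$ the bound (1.1) holds with*
$$\delta=\frac{3(1-\theta)}{88}=\frac{171}{5632}>\frac1{33}.$$

**Theorem 2.** *If $g$ is the Eisenstein series, then for all $q$ and $\chi$ the bound (1.1) holds with*
$$\delta=\frac{3(1-\theta)}{104}=\frac{171}{6656}>\frac1{39}.$$
*In particular $L(\frac12,f)\ll q^{1/4-1/78}$.*

The implied constants depend only on $g$, $\varepsilon$ and the bound for the archimedean parameter of $f$. We treat only the level aspect over $\mathbb Q$, whereas [HY] and [Ya] treat all aspects over number fields. For trivial $\chi$ the stronger exponent $25/384$ is known at prime level [BK1, Zac], and we do not improve it.

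The main new ingredient is a second moment of Burgess strength. Below, $\sigma$ runs over weight $0$ newforms with trivial nebentypus and level $M_\sigma\mid N$, and $d\sigma$ is the spectral measure defined in §2.

**Theorem 3.** *Let $\chi$ be primitive modulo $q$, and let $(N,q)=1$. Then*
$$\mathcal S(N,\chi):=\int_{M_\sigma\mid N}|L(\tfrac12,\sigma\otimes\chi)|^2e^{-|t_\sigma|}d\sigma\ll (Nq)^\varepsilon\Big(q^{(3+\theta)/4}(N+q^\theta)^{1/4}+Nq^\theta\Big).$$

For comparison, the Blomer–Harcos bound [BH] for a single term is $N^{1/2}q^{3/4}+Nq^{1/2}$. Khan [Kh] bounds the holomorphic analogue of the whole sum by $N+q$ when $N$ and $q$ are prime.

**Method and credits.** Like [HY] and [Ya], we follow Michel–Venkatesh [MV]. This turns an amplified moment into a dual moment involving $L(\frac12,\sigma)L(\frac12,\sigma\otimes\chi)$. Yang observed that the levels $N=\nu_1^2\nu_2^2$ dominate. For general $\chi$, those papers bound each $L(\frac12,\sigma\otimes\chi)$ separately. We make two changes.

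1. We amplify the whole dual family at once, which gives Theorem 3. The amplifier is the one used for a single form by Duke–Friedlander–Iwaniec [DFI1], Venkatesh [V] and Wu [W]. It does not require an eigenform. The $L^4$-norms that arise are controlled because the extremal vector is essentially bounded.
2. We control $L(\frac12,\sigma)$ by the Weyl bound at square level [HPY]. For cuspidal $g$ we combine this with a fifth moment in the spirit of [KY, BK1], averaged over the amplifier.

If the Weyl bound is replaced by convexity, the same proof gives $\delta>1/36$ in Theorem 1 and $\delta>1/45$ in Theorem 2.

## 2. Notation and quoted results

We write $A\preceq B$ for $A\ll_\varepsilon (qN)^\varepsilon B$, where $N$ is the auxiliary level in use. All other levels and reciprocal heights will be bounded by fixed powers of $qN$. We put $d^\times y=dy/|y|$, $dz=dx\,dy/y^2$ and $\psi(M)=[\mathrm{SL}_2(\mathbb Z):\Gamma_0(M)]$. The letter $\nu$ denotes a prime.

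A function of *level $M$* is automorphic for $\Gamma_0(M)$, with weight $0$ and trivial character unless stated otherwise. Nonzero weights use unitary automorphy factors. The symbols $\int F$, $\langle\cdot,\cdot\rangle$ and $\|\cdot\|$ refer to the probability measure on $\Gamma_0(M)\backslash\mathbb H$, so they do not depend on $M$. Put $F_{[d]}(z)=F(dz)$. Let $\mathrm{Tr}_M$ be the orthogonal projection from a higher level to level $M$.

**Hecke operators.** For $F$ of level $M$ and $(n,M)=1$, put $P_nF=\mathrm{Tr}_MF_{[n]}$. The normalised Hecke operators, and the eigenvalue $\omega_u(n)$ of $P_n$ on an eigenform $u$, satisfy
$$T_n=n^{-1/2}\sum_{e^2\mid n}\psi(n/e^2)P_{n/e^2},\qquad \omega_u(n)=\frac{\sqrt n}{\psi(n)}\sum_{e^2\mid n}\frac{\mu(e)}e\lambda_u(n/e^2).\tag{2.1}$$
With a nebentypus, the first formula holds with unimodular coefficients inserted.

Let $u$ be a level one eigenform of any weight, and suppose $\nu\mid a\mid M$ and $\nu\nmid M/a$. Then
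$$\mathrm{Tr}_{M/\nu}\,u_{[a]}=\begin{cases}\frac{\sqrt\nu\,\lambda_u(\nu)}{\nu+1}u_{[a/\nu]},&\nu\,\|\,a,\\[2pt] \frac{\lambda_u(\nu)}{\sqrt\nu}u_{[a/\nu]}-\frac1\nu u_{[a/\nu^2]},&\nu^2\mid a.\end{cases}\tag{2.2}$$

**The spectrum.** The letter $\sigma$ denotes a weight $0$ newform with trivial nebentypus, level $M_\sigma$ and spectral parameter $t=t_\sigma$. It is either cuspidal, or Eisenstein with $\lambda_\sigma(n)=\sum_{ab=n}\eta(a)\bar\eta(b)(a/b)^{it}$, where $\eta$ is primitive of conductor $\sqrt{M_\sigma}$. We normalise
$$\sigma(z)=\sigma_0(y)+\sum_{n\ne0}\frac{\lambda_\sigma(n)}{\sqrt{|n|}}W_\sigma(|n|y)e(nx),\qquad W_\sigma(y)=\sqrt{y\cosh\pi t}\,K_{it}(2\pi y).$$
Here $\lambda_\sigma(-n)=\pm\lambda_\sigma(n)$ is real. The constant term $\sigma_0$ vanishes unless $\eta=1$. In that case $\sigma$ is a multiple of $E_0(z,\frac12+it)$, where $E_0(z,v)=y^v+\cdots$ is the level one Eisenstein series.

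For square-integrable $F$ of level $M$,
$$F=\int F+\int_{M_\sigma\mid M}\ \sum_{d,d'\mid M/M_\sigma}\langle F,\sigma_{[d]}\rangle\,\Omega_\sigma^{-1}(d,d')\,\sigma_{[d']}\,d\sigma.\tag{2.3}$$
The measure $d\sigma$ gives mass $\|\sigma\|^{-2}$ to a cusp form and is the Plancherel measure on the Eisenstein families. The matrix $\Omega_\sigma$ is the normalised Gram matrix of the $\sigma_{[d]}$. Both it and its inverse have norm $O(M^\varepsilon)$. See [BM, §5] and [Yo, §8]. We put
$$\|F\|_\sigma^2=\sum_{d\mid M/M_\sigma}|\langle F,\sigma_{[d]}\rangle|^2.$$

**Quoted results.** Besides convexity bounds, we use the following.

**(A)** [KS, I, DFI3] A newform $u$ of analytic conductor $C$ satisfies $|\lambda_u(n)|\le\tau(n)n^\theta$ and $\sum_{n\le Y}|\lambda_u(n)|^2\ll (CY)^\varepsilon Y$. Maass forms have $|\operatorname{Im}t|\le\theta$. Cusp forms have $L(1,\mathrm{Ad}\,u)\ll C^\varepsilon$.

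**(B)** The spectral large sieve [DI, Theorem 2] gives, for $T\ge1$,
$$\int_{M_\sigma\mid M,\ |t|\le T}\Big|\sum_{n\le Y}a_n\lambda_\sigma(n)\Big|^2d\sigma\ll (MY)^\varepsilon(MT^2+Y)\sum|a_n|^2.$$
With the approximate functional equation it yields $\int_{M_\sigma\mid M}|L(\frac12,\sigma)|^{j}e^{-|t|}d\sigma\ll M^{1+\varepsilon}$ for $j=0,2,4$.

**(C)** Kuznetsov's formula and Weil's bound give (see e.g. [BM]), for $(n,M)=1$,
$$\int_{M_\sigma\mid M,\ |t|\le T}|\lambda_\sigma(n)|^2d\sigma\ll (MnT)^\varepsilon(MT^2+\sqrt n).$$

**(D)** We have $L(\frac12,\sigma)\ge0$ [G]. If $M_\sigma$ is the square of an odd squarefree integer, then
$$L(\tfrac12,\sigma)\ll \big(M_\sigma(1+|t|)^2\big)^{1/6+\varepsilon}.$$
This is [HPY, Corollary 1.2] for cusp forms and [PY] for Eisenstein series.

**Regularisation.** This is needed only for Theorem 2. A function is *of finite type* if at each cusp it is a finite combination of terms $y^\mu\log^jy$ plus a rapidly decaying function. Suppose no exponent $\mu$ equals $1$. The regularised integral is defined by truncating at height $Y$, discarding the terms $Y^{\mu-1}\log^jY$, and letting $Y\to\infty$ ([Zag], [MV, §4.3]).

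We keep the notation $\int$ and $\langle\cdot,\cdot\rangle$ for it. It is independent of the level, is invariant under $\mathrm{GL}_2^+(\mathbb Q)$, and makes $\Delta$ symmetric. Rankin–Selberg unfolding remains valid for large $\operatorname{Re}s$, once the terms $y^\mu\log^jy$ are deleted from the constant term.

Fix a large absolute constant $A$ and put $d^\flat\sigma=(1+|t|)^{-A}d\sigma$.

**Lemma 4.** *If $|a_n|\le1$ and $j\in\{1,2\}$, then*
$$\int_{M_\sigma\mid M}\Big|\sum_{n\ge1}a_n\frac{\lambda_\sigma(n)}{\sqrt n}W_\sigma(ny)\Big|^{2j}d^\flat\sigma\preceq M+y^{-j}.$$

*Proof.* The Mellin transform of $W_\sigma$ is
$$\widetilde W_\sigma(s)=\tfrac14\sqrt{\cosh\pi t}\;\pi^{-s-1/2}\prod_\pm\Gamma\Big(\frac{s+1/2\pm it}2\Big).$$
It is $O((1+|t|)^{O(1)}(1+|s|)^{-2})$ on the lines $\operatorname{Re}s=0$ and $\operatorname{Re}s=1$.

On a dyadic block $n\asymp Y$, apply Mellin inversion on the first line if $Yy\le1$, and on the second otherwise. If $j=2$, fix $M_\sigma$ and linearise the square by the Hecke relations. By (B), the block has $L^{2j}(d^\flat\sigma)$-norm
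$$\ll (MY)^\varepsilon\min(1,(Yy)^{-1})(M+Y^j)^{1/(2j)}.$$
Now sum over the blocks. ∎

## 3. Proof of Theorem 3

The case $q=1$ is contained in (B), so let $q>1$. Put
$$UF(z)=\frac1q\sum_{a\bmod q}F\Big(z+\frac aq\Big),\qquad U_\chi F(z)=\frac1q\sum_{a\bmod q}\bar\chi(a)F\Big(z+\frac aq\Big).$$

**Lemma 5.** *If $F$ is smooth of level $M$ and $(M,q)=1$, then*
$$\Big|UF(z)-\int F\Big|^2\preceq\Big(My+q^{\theta-1}\big(M+\sqrt q+(qy)^{-2}\big)\Big)\|(1+\Delta)^AF\|^2.$$

*Proof.* By (2.3) and Cauchy–Schwarz, it suffices to bound $\int|U\sigma_{[d]}(z)|^2d^\flat\sigma$ for each $d\mid M$. The constant term of $E_0(dz,\frac12+it)$ has modulus at most $2\sqrt{dy}$. So constant terms contribute $O(My)$.

For $\sigma'=\sigma-\sigma_0$, the Hecke relations give
$$U\sigma'_{[d]}(z)=q^{-1/2}\sum_{e\mid q}\mu(e)e^{-1/2}\lambda_\sigma(q/e)\,\sigma'(eqdz).$$
Bound one factor $|\lambda_\sigma(q/e)|$ by (A). Then apply Cauchy–Schwarz, (C) and Lemma 4. (A similar step appears in [BM].) This gives
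$$\int|\lambda_\sigma(q/e)\sigma'(eqdz)|^2d^\flat\sigma\preceq q^\theta(M+\sqrt q)^{1/2}(M+(qy)^{-2})^{1/2}.\qquad∎$$

Let $R\ge(Nq)^\varepsilon$, and let $\mathcal R$ be the set of primes in $[R,2R]$ not dividing $Nq$. We may assume that $Nq$ is large, so $|\mathcal R|\gg R/\log R$.

**Lemma 6.** *If $H$ has level $N$ and $|c_r|\le1$, then*
$$\Big\|\frac1{|\mathcal R|}\sum_{r\in\mathcal R}c_rH_{[r]}\Big\|^2\preceq\Big|\int H\Big|^2+\frac{\|(1+\Delta)H\|^2}R.$$

*Proof.* We may assume $\int H=0$. For $r\ne r'$ we have $\langle H_{[r]},H_{[r']}\rangle=\langle P_rH,P_{r'}H\rangle$. Hence the left side is at most $|\mathcal R|^{-1}\big(\|H\|^2+\sum_r\|P_rH\|^2\big)$. By (A), $\sum_r\omega_\sigma(r)^2\preceq(1+|t|)^\varepsilon$, and the lemma follows from (2.3). ∎

Put $T=(\log Nq)^2$ and $\mathcal E^2=q^{\theta-1}(NR^2+\sqrt q)$. Let $\sigma_\chi$ be obtained by multiplying the $n$-th Fourier coefficient of $\sigma$ by $\chi(n)$.

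**Proposition 7.** *If $\operatorname{Im}w\gg1/(q\sqrt N)$, then*
$$\int_{M_\sigma\mid N,\ |t|\le T}|\sigma_\chi(w)|^2d\sigma\preceq q\,(R^{-1}+\mathcal E+\mathcal E^2).$$

*Proof.* If $\operatorname{Im}w\ge R/q$, Lemma 4 gives the bound $N+q/R$, which suffices. So assume $\operatorname{Im}w<R/q$.

Choose a smooth point-pair invariant $k\ge0$ of mass $1$, supported at distance at most $1/(10T)$, with derivatives of each fixed order $\preceq1$. Its Selberg transform satisfies $h(t)\ge\frac12$ for $|t|\le T$. Define compactly supported functions $\mathcal K,\mathcal K^+$ of level $N$ by requiring, for all $F$ of level $N$,
$$\langle F,\mathcal K\rangle=U_\chi(k*k*F)(w),\qquad \langle F,\mathcal K^+\rangle=U(k*k*F)(w).$$
Then $|\mathcal K|\le\mathcal K^+$. Since $\chi$ is primitive, $|\langle\sigma,\mathcal K\rangle|=h(t)^2q^{-1/2}|\sigma_\chi(w)|$. By Bessel's inequality it suffices to prove
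$$\|\mathcal K\|^2\preceq R^{-1}+\mathcal E+\mathcal E^2.$$

*Reduction to a bounded function.* Lemma 5 and duality give $\|\mathcal K^+-1\|\preceq\mathcal E$. Put $\mathcal K_1=\mathcal K\cdot 1_{\{\mathcal K^+\le2\}}$. Then $|\mathcal K-\mathcal K_1|\le2|\mathcal K^+-1|$. So it remains to show that $D:=\|\mathcal K_1\|^2\preceq R^{-1}+\mathcal E$.

Let $F=\mathcal K_1-\int\mathcal K_1$ and $\Phi=k*F$. Then $|F|\le4$ and $\|F\|^2\le D$. Since $U_\chi$ kills constants,
$$D=\langle\mathcal K_1,\mathcal K\rangle=\int_{\mathbb H}k(w,z)\,U_\chi\Phi(z)\,dz.$$

*Amplification.* We have $U_\chi\Phi(rz)=\bar\chi(r)U_\chi(\Phi_{[r]})(z)$. Substituting $z\mapsto rz$ and averaging over $r$ gives
$$D=\int_{\mathbb H} U_\chi\Psi_z(z)\,dz,\qquad \Psi_z=\frac1{|\mathcal R|}\sum_{r\in\mathcal R}\bar\chi(r)k(w,rz)\,\Phi_{[r]}.$$
The variable $z$ stays within bounded distance of $w/R$. Hence $(qR\sqrt N)^{-1}\ll\operatorname{Im}z\ll q^{-1}$.

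By Cauchy–Schwarz, $|U_\chi\Psi_z|^2\le U(|\Psi_z|^2)$. Expand the square and apply Lemma 5 at level $Nrr'$ to each term. We get
$$D^2\preceq\sup_z\|\Psi_z\|^2+\frac{\mathcal E}{|\mathcal R|^2}\sum_{r,r'}\big\|(1+\Delta)^A\big(\Phi_{[r]}\overline{\Phi_{[r']}}\big)\big\|.\tag{3.1}$$
The first term is $\preceq D/R$ by Lemma 6.

*The products.* Fix a smooth compactly supported point-pair invariant $k_0\ge0$ that is at least $1$ at distance at most $1$. Put $G=k_0*|F|^2$. By Cauchy–Schwarz, $|\nabla^j\Phi|^2\preceq G$ for each fixed $j$. Since $z\mapsto rz$ is an isometry, Leibniz's rule shows that each norm in the sum in (3.1) is $\preceq\langle G_{[r]},G_{[r']}\rangle^{1/2}$.

We have $\int G\ll D$. Because $F$ is bounded, we also have $\|(1+\Delta)G\|^2\ll\int|F|^4\ll D$. Cauchy–Schwarz and Lemma 6 now give
$$\frac1{|\mathcal R|^2}\sum_{r,r'}\langle G_{[r]},G_{[r']}\rangle^{1/2}\le\Big\|\frac1{|\mathcal R|}\sum_rG_{[r]}\Big\|\preceq D+\sqrt{D/R}.$$
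Thus $D^2\preceq D/R+\mathcal E\big(D+\sqrt{D/R}\big)$. Either $D\le1/R$, or $\sqrt{D/R}\le D$ and we may divide by $D$. In both cases $D\preceq R^{-1}+\mathcal E$. ∎

*Proof of Theorem 3.* The range $|t|>T$ is negligible by convexity. For $|t|\le T$, let $a\in\{0,1\}$ be the parity of $\sigma_\chi$, and put
$$u_\sigma(y)=\sum_{n\ge1}\frac{\chi(n)\lambda_\sigma(n)}{\sqrt n}(ny)^aW_\sigma(ny).$$
This is a constant multiple of $(y\partial_x)^a\sigma_\chi(iy)$. Since $\sigma_\chi=h(t)^{-1}k*\sigma_\chi$, we have $|u_\sigma(y)|^2\preceq(k_0*|\sigma_\chi|^2)(iy)$.

The function $L(s,\sigma\otimes\chi)$ is entire of conductor $M_\sigma q^2$. Its functional equation gives $|u_\sigma(y)|=|u_\sigma(1/(M_\sigma q^2y))|$. Moreover
$$\int_0^\infty u_\sigma(y)\,d^\times y=\widetilde W_\sigma(a)L(\tfrac12,\sigma\otimes\chi),\qquad \widetilde W_\sigma(a)\gg T^{-1/2}.$$
Hence
$$|L(\tfrac12,\sigma\otimes\chi)|^2\preceq1+\int_{1/(q\sqrt N)}^{Nq}|u_\sigma(y)|^2d^\times y.$$
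Proposition 7 therefore gives $\mathcal S(N,\chi)\preceq q(R^{-1}+\mathcal E+\mathcal E^2)$. The theorem follows on taking
$$R=(Nq)^\varepsilon\max\Big(1,\big(q^{1-\theta}/(N+q^\theta)\big)^{1/4}\Big).\qquad∎$$

## 4. An Eisenstein series and its unfolding

From now on $\chi\bmod q$ is arbitrary. Let it be induced by the primitive character $\chi^*\bmod q^*$, and put $m=q/q^*$. We take $q$ large and put $\rho=1/\log q$. Call $N$ *admissible* if $N\le q^{2/3}$, $(N,q)=1$, and $N$ has at most $100$ prime factors counted with multiplicity.

For a bounded integer $\kappa$ with $\chi(-1)=(-1)^\kappa$, put
$$E(z,s)=\frac12\sum_{(c,d)\ne(0,0)}\bar\chi(d)\frac{y^s}{|qcz+d|^{2s}}\Big(\frac{|qcz+d|}{qcz+d}\Big)^\kappa,\qquad \mathsf E(z)=\sqrt q\,E(z,\tfrac12).$$
These have level $q$, weight $\kappa$ and character $\chi$. Apply Poisson summation in $d$, using
$$\sum_{d\bmod q}\bar\chi(d)e(hd/q)=\tau(\bar\chi^*)\sum_{l\mid(h,m)}l\,\mu(m/l)\bar\chi^*(m/l)\chi^*(h/l).$$
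One finds that $E(z,s)$ is holomorphic near $s=\frac12$. (When $q^*=1$, the poles of the two constant terms cancel.) One also finds
$$\mathsf E(z)=\sqrt{qy}\,(C_0+C_1\log y)+\sum_{l\mid m}c_l\sum_{n\ne0}\frac{\lambda_E(|n|)}{\sqrt{|n|}}V(lny)e(lnx).\tag{4.1}$$
Here $C_0,C_1\preceq1$, $|c_l|\le1$, $\lambda_E=1*\chi^*$, and
$$V(y)=\chi(\operatorname{sgn}y)\sqrt{|y|}\int_{\mathbb R}\frac{(x-i\operatorname{sgn}\kappa)^{|\kappa|}}{(1+x^2)^{(|\kappa|+1)/2}}e(-xy)\,dx.$$
The integral is a constant coefficient differential operator of order $|\kappa|$ applied to $|y|^{|\kappa|/2}K_{|\kappa|/2}(2\pi|y|)$. So for $y>0$, each of $V(\pm y)$ is a fixed finite combination of functions $y^{1/2+a}K_b(2\pi y)$ with $a\pm b\in\mathbb Z_{\ge0}$.

Let $E^{(qM)}(z,s)$ be the Eisenstein series at $\infty$ of level $qM$, weight $\kappa$ and character $\chi$. For $\varphi$ of finite type and level $M$, define
$$J(\varphi,s)=L(2s,\bar\chi)\,\frac\pi3\psi(qM)\int\varphi\,\overline{\mathsf E}\,E^{(qM)}(\cdot,s).$$
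Sorting the terms of $E(Nz,s)$ by $e=(d,N)$ gives
$$E(Nz,s)=N^sL(2s,\bar\chi)\sum_{eM=N}\frac{\bar\chi(e)}{e^{2s}}\prod_{\nu\mid M}\Big(1-\frac{\bar\chi(\nu)}{\nu^{2s}}\Big)E^{(qM)}(z,s).$$
By Möbius inversion, $L(2s,\bar\chi)E^{(qM)}(z,s)$ is holomorphic near $s=\frac12$. So is $J(\varphi,s)$, provided all exponents of $\varphi$ have real part at least $\frac12$. For such $\varphi$ of level $N$, we deduce
$$\sqrt N\,\Big|\int\varphi\,\mathsf E_{[N]}\overline{\mathsf E}\Big|\ll q^{-1/2}\sum_{M\mid N}|J(\mathrm{Tr}_M\varphi,\tfrac12)|.\tag{4.2}$$

For large $\operatorname{Re}s$, unfolding (with the convention of §2) gives
$$J(\varphi,s)=L(2s,\bar\chi)\int_0^\infty\!\!\int_0^1\varphi\,\overline{\mathsf E}\,y^s\,dz=J_0(\varphi,s)+J_1(\varphi,s).$$
Here $J_0$ comes from the constant term in (4.1), and $J_1$ from the other terms. Write $\mathcal J_d(v,s)=J_1(E_0(d\,\cdot,v),s)$.

**Lemma 8.** *Let $dM_\sigma$ divide an admissible integer. Then*
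$$J_1(\sigma_{[d]},s)=L(s,\sigma)L(s,\sigma\otimes\bar\chi^*)H_\sigma(s)Q_{\sigma,d}(s),$$
*where $H_\sigma$ and $Q_{\sigma,d}$ are holomorphic for $\operatorname{Re}s>\frac14$, and*
$$H_\sigma(s)\ll_s e^{-3|t|/2},\qquad Q_{\sigma,d}(\tfrac12)\preceq m^\theta.$$
*The same formula continues $\mathcal J_d(v,s)$ meromorphically, and $\mathcal J_d(v,s)\preceq\sqrt q$ in the region*
$$|s-\tfrac12|=\rho,\quad|v-1|\le2\rho,\quad|v+s-\tfrac32|\ge\tfrac\rho2,\quad|v-s-\tfrac12|\ge\tfrac\rho2.\tag{4.3}$$

*Proof.* Since $(d,m)=1$, multiplying the Fourier series gives
$$J_1(\sigma_{[d]},s)=L(2s,\bar\chi)H_\sigma(s)\sum_{l\mid m}\bar c_l(dl)^{1/2-s}\sum_{n\ge1}\frac{\lambda_\sigma(ln)\overline{\lambda_E(dn)}}{n^s},$$
where $H_\sigma(s)=\int_0^\infty W_\sigma(y)\overline{(V(y)\pm V(-y))}\,y^{s-1}d^\times y$. By the description of $V$, the function $H_\sigma$ is a fixed combination of the functions
$$\frac{\sqrt{\cosh\pi t}}{\pi^{s}\,\Gamma(s+a)}\prod_{\pm,\pm}\Gamma\Big(\frac{s+a\pm b\pm it}2\Big).$$
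Stirling's formula gives the bound for $H_\sigma$.

For the Euler factors, suppose $\sum a_jx^j=(1-a_1x+ax^2)^{-1}$ and $\sum b_jx^j=(1-b_1x+bx^2)^{-1}$. Then $\sum_ja_{i+j}b_jx^j$ is the degree four Rankin–Selberg factor multiplied by
$$1-abx^2\quad(i=0),\qquad a_i-aa_{i-1}b_1x+a^2ba_{i-2}x^2\quad(i\ge1,\ a_{-1}=0).$$
Apply this with $x=p^{-s}$. At primes $p\mid l$ take $a_j=\lambda_\sigma(p^j)$ and $b_j=\overline{\lambda_E(p^j)}$. At all other primes interchange the two sequences. This gives the factorisation. The primes dividing $l$ contribute $\preceq l^\theta$ to $Q_{\sigma,d}(\frac12)$, and all other factors contribute $\preceq1$.

For $E_0(\cdot,v)$, put $it=v-\frac12$ and replace $\sqrt{\cosh\pi t}$ by $2/\xi(2v)$, where $\xi$ is the completed zeta function. In the region (4.3) we have $|\lambda_\sigma(p^j)|\le(j+1)p^{j(1/2+2\rho)}$, so $Q\preceq\sqrt m$. By the functional equation, $L(s-v+\frac12,\bar\chi^*)\preceq\sqrt{q^*}$. Every other factor is $\preceq1$, because (4.3) keeps a distance $\gg\rho$ from all poles. ∎

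## 5. The reciprocity inequality

From now on $g$ denotes a level one vector, of some bounded even weight $k_g$, in the representation generated by the given form. The weight is chosen in §7. Thus
$$g(z)=g_0(y)+\sum_{n\ne0}\frac{\lambda_g(|n|)}{\sqrt{|n|}}W_g(ny)e(nx).$$
In the cuspidal case $g_0=0$, and we take $W_g$ real. In the Eisenstein case $g$ is the series $\mathsf E$ of level $1$ and weight $k_g$. Put
$$\varphi_N=g_{[N]}\bar g,\qquad I(N)=\sqrt N\,\Big|\int\varphi_N\,\mathsf E_{[N]}\overline{\mathsf E}\Big|,\qquad \beta(N)=\prod_{\nu\mid N}\frac{1+|\lambda_g(\nu)|}{\sqrt\nu},$$
$$Z(N)=\int_{M_\sigma\mid N}L(\tfrac12,\sigma)^2\,\|\varphi_N\|_\sigma^2\,e^{-2|t|}d\sigma.$$

**Proposition 9.** *For admissible $N$,*
$$I(N)\preceq\beta(N)+Z(N)^{1/2}(N+q^\theta)^{1/8}q^{-(1-\theta)/8}.$$

*Proof.* Fix $M\mid N$ and put $\varphi=\mathrm{Tr}_M\varphi_N$. By (4.2), we must estimate $J(\varphi,\frac12)$. We will show that on the circle $|s-\frac12|=\rho$, the function $J(\varphi,s)$ differs from its spectral part by $\preceq\sqrt q\,\beta(N)$.

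*Step 1: the degenerate periods.* Put $A_d(v)=\int\varphi_NE_0(d\,\cdot,v)$. We claim that
$$A_d(v)\preceq\beta(N)\qquad(d\mid N,\ \ \rho/2\le|v-1|\le2\rho).\tag{5.1}$$

Consider more generally $\int g_{[a]}\,\bar g_{[b]}\,E_0(d\,\cdot,v)$ with $(a,b,d)=1$. At a prime $\nu\mid abd$, either the largest or the smallest of the three valuations is attained only once. The Fricke involution of level $[a,b,d]$ interchanges these two cases. In the first case, (2.2) lowers the largest valuation.

After $O(1)$ such steps we reach $a=b=d=1$. Each step costs a factor $O(1)$. It costs $O(\beta(\nu))$ if it is applied to $g$ or $\bar g$. Starting from $(N,1,d)$, the first step at each $\nu\mid N$ can be applied to $g$ or $\bar g$. Finally, $\int|g|^2E_0(\cdot,v)$ is a fixed meromorphic function, so it is $O(\rho^{-O(1)})$. This proves (5.1).

*Step 2: the term $J_0$.* By (4.1) and unfolding,
$$J_0(\varphi,s)=L(2s,\bar\chi)\sqrt q\,(\bar C_0+\bar C_1\partial_v)B(v)\big|_{v=s+1/2}.$$
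Here $B(v)$ is $\frac\pi3\psi(M)$ times the integral of $\varphi$ against $\sum_{\Gamma_\infty\backslash\Gamma_0(M)}(\operatorname{Im}\gamma z)^v$. Explicitly,
$$B(v)=\frac{\pi\psi(M)}{3M^v}\prod_{\nu\mid M}(1-\nu^{-2v})^{-1}\sum_{e\mid M}\frac{\mu(e)}{e^v}A_{M/e}(v).$$
By (5.1) and Cauchy's estimate, $J_0(\varphi,s)\preceq\sqrt q\,\beta(N)$ on the circle.

*Step 3: removing the growth of $\varphi_N$.* If $g$ is cuspidal, put $\Theta=0$. Suppose $g$ is Eisenstein. For $\gamma\in\mathrm{SL}_2(\mathbb Z)$, let $c$ be the gcd of $N$ and the lower left entry of $\gamma$. Up to rapid decay,
$$\varphi_N(\gamma z)=g_0(c^2y/N)\overline{g_0(y)}=\operatorname{Res}_{v=1}a_c(v)(cy)^v,$$
where $a_c$ is a cubic polynomial in $1/(v-1)$ with coefficients $\preceq N^{-1/2}$.

The leading term of $E_0(d\gamma z,v)$ is $\big((c,d)^2/cd\big)^v(cy)^v$. The matrix $\big(((c,d)^2/cd)^v\big)_{c,d\mid N}$ is a tensor product of matrices $(\nu^{-v|i-j|})$, whose determinants are powers of $1-\nu^{-2v}$. So its inverse is holomorphic and bounded near $v=1$. Let $(b_d)$ be the image of $(a_c)$ under this inverse, and put
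$$\Theta=\sum_{d\mid N}\operatorname{Res}_{v=1}b_d(v)E_0(d\,\cdot,v).$$
At each cusp, $\varphi_N-\Theta$ is a polynomial in $\log y$ up to rapid decay. Hence it is square-integrable, together with all its derivatives. Also $\langle\Theta,\sigma_{[d]}\rangle=0$, because a power of $\Delta$ kills $\Theta$.

Write the residue as an integral over $|v-1|=\rho/2$. Then (2.2) and Lemma 8 give, for $|s-\frac12|=\rho$,
$$J_1(\mathrm{Tr}_M\Theta,s)\preceq\sqrt{q/N}\le\sqrt q\,\beta(N).$$

*Step 4: spectral expansion.* Apply (2.3) to $\varphi-\mathrm{Tr}_M\Theta$. For large $\operatorname{Re}s$,
$$J_1(\varphi-\mathrm{Tr}_M\Theta,s)=\int_{M_\sigma\mid M}\sum_{d,d'}\langle\varphi_N,\sigma_{[d]}\rangle\,\Omega_\sigma^{-1}(d,d')\,J_1(\sigma_{[d']},s)\,d\sigma.\tag{5.2}$$
By Lemma 8, the same integral defines a holomorphic function $J^{\rm sp}(s)$ in the strip $\frac14<\operatorname{Re}s<1$. When (5.2) is continued across $\operatorname{Re}s=1$, only the family $\eta=1$ meets a pole. That family contributes
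$$\frac1{12i}\int_{(1/2)}\mathcal I(v,s)\,dv,\qquad\mathcal I(v,s)=\frac{\xi(2v)}{\xi(2-2v)}\sum_{d,d'\mid M}A_d(v)\,\Omega_v^{-1}(d,d')\,\mathcal J_{d'}(v,s).$$
The poles that cross the contour are $v=\frac32-s$ and $v=s-\frac12$, and $\mathcal I$ is invariant under $v\mapsto1-v$. So in the strip, the continuation of (5.2) is $J^{\rm sp}(s)$ plus an absolute constant times the meromorphic function $\operatorname{Res}_{v=3/2-s}\mathcal I(v,s)$.

To bound this residue we need $\Omega_v^{-1}$ near $v=1$. Let $\omega_v(n)$ be the eigenvalue of $P_n$ on $E_0(\cdot,v)$. Then $\Omega_v$ is the tensor product over $\nu^a\,\|\,M$ of the matrices $(\omega_v(\nu^{|i-j|}))_{0\le i,j\le a}$. Gram–Schmidt, carried out with (2.2), shows that such a matrix has determinant $(1-\omega_v(\nu)^2)^a(1-\nu^{-2})^{a-1}$. Moreover
$$1\pm\omega_v(\nu)=\frac{(\nu^v\pm1)(\nu^{1-v}\pm1)}{\nu+1}.$$
Hence $\Omega_v^{-1}\preceq1$ for $\rho/2\le|v-1|\le2\rho$.

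For $|s-\frac12|=\rho$, write the residue as an integral over $|v+s-\frac32|=\rho/2$. This circle encloses no other pole. By (5.1) and Lemma 8, the residue is $\preceq\sqrt q\,\beta(N)$.

*Step 5: conclusion.* The function $J(\varphi,s)-J^{\rm sp}(s)$ is holomorphic in $|s-\frac12|\le\rho$. By Steps 2–4 it is $\preceq\sqrt q\,\beta(N)$ on the boundary, and hence at $s=\frac12$. Lemma 8 and Cauchy–Schwarz give
$$|J^{\rm sp}(\tfrac12)|^2\preceq Z(N)\,m^{2\theta}\mathcal S(N,\bar\chi^*).$$
By Theorem 3,
$$m^{2\theta}\mathcal S(N,\bar\chi^*)\preceq q^{(3+\theta)/4}(N+q^\theta)^{1/4}+Nq^{2\theta}.$$
The first term dominates, since $N\le q^{2/3}$ and $\theta<1/7$. Now apply (4.2). ∎

## 6. Bounds for $Z(N)$

Let $X$ be a fixed power of $q$ with $X\le q^{1/10}$. Let $\mathcal L$ be the set of primes in $[X,2X]$ not dividing $q$, and put
$$\mathcal N=\{\nu_1^2\nu_2^2:\ \nu_1\ne\nu_2\in\mathcal L\}.$$
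By (A), $\sum_{\nu\in\mathcal L}\beta(\nu)^2\preceq1$. Put $\alpha=2/3$ if $g$ is cuspidal and $\alpha=4/3$ if $g$ is Eisenstein.

**Proposition 10.** *For admissible $N$ we have $Z(N)\preceq N^{1/2}$. Moreover*
$$\sum_{N\in\mathcal N}Z(N)\preceq X^{2+\alpha}.$$

*Proof for Eisenstein $g$.* The formula (4.2) and the first part of Lemma 8 remain valid with the level one series $g$ in place of $\mathsf E$. Apply them to $\varphi=\sigma_{[d]}$. The term $J_0$ vanishes, because the whole constant term is deleted in the unfolding. Each $\mathrm{Tr}_M\sigma_{[d]}$ is a combination of the $\sigma_{[d']}$ with coefficients $\preceq1$. Since $\bar\sigma=\pm\sigma$, we obtain
$$\|\varphi_N\|_\sigma\preceq N^{-1/2}L(\tfrac12,\sigma)^2.$$
By convexity and the fourth moment in (B), the forms with $M_\sigma=M$ contribute $\preceq M^{3/2}/N$ to $Z(N)$. This proves the first bound.

Now let $N\in\mathcal N$. The levels $M<N$ satisfy $M\ll X^3$, so they contribute $\preceq X^{1/2}$. By (D) and (B), the level $M=N$ contributes $\preceq N^{1/3}\ll X^{4/3}$. ∎

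*Proof for cuspidal $g$.* Since $g$ is bounded, $\int\|\varphi_N\|_\sigma^2d\sigma\preceq1$. Convexity then gives the first bound. Now let $N=\nu_1^2\nu_2^2\in\mathcal N$ and write $\varphi=\varphi_N$.

*Symmetry.* The automorphy of $g$ gives $\varphi(-1/(Nz))=\overline{\varphi(z)}$. Since the Fourier coefficients of $g$ are real, $\varphi(-\bar z)=\overline{\varphi(z)}$. Hence $\varphi$ is invariant under $\iota:z\mapsto1/(N\bar z)$. Its even and odd parts are
$$\varphi^a=\tfrac12\big(\varphi+(-1)^a\bar\varphi\big),\qquad a=0,1.$$

*Old forms.* By (2.2), $\|\mathrm{Tr}_{N/\nu_i}\varphi\|\ll\beta(\nu_i)$. Let $M_\sigma<N$. If $dM_\sigma\ne N$, then $\sigma_{[d]}$ has level $N/\nu_1$ or $N/\nu_2$. If $dM_\sigma=N$, then $\iota$ carries $\sigma_{[d]}$ to $\pm\sigma$, which reduces us to the previous case. Therefore
$$\int_{M_\sigma<N}\|\varphi\|_\sigma^2\,d\sigma\preceq\beta(\nu_1)^2+\beta(\nu_2)^2.\tag{6.1}$$
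The right side summed over $\mathcal N$ is $\preceq X$. By convexity, old forms contribute $\preceq X^{3/2}\cdot X$ to $\sum Z(N)$, which is acceptable.

For new forms, (D) bounds one factor $L(\frac12,\sigma)$ by $X^{2/3+\varepsilon}(1+|t|)$. So it suffices to prove
$$\sum_{N\in\mathcal N}\int_{M_\sigma=N}L(\tfrac12,\sigma)\,|\langle\varphi_N,\sigma\rangle|^2e^{-1.6|t|}d\sigma\preceq X^2.\tag{6.2}$$

*The central value as an operator.* The point-pair invariant $k_x=x(8\pi)^{-1/2}e^{-x\cosh\operatorname{dist}}$ has Selberg transform $\sqrt xK_{it}(x)$. Define
$$\Lambda_aF=\sum_{(c,N)=1}\frac{T_c}{\sqrt c}\int_{2\pi c/\sqrt N}^\infty x^a\,(k_x*F)\,d^\times x.$$
It acts on each $\sigma_{[d]}$ by the scalar
$$\Lambda_a(\sigma)=\int_{1/\sqrt N}^\infty\ \sum_{(c,N)=1}\frac{\lambda_\sigma(c)}{\sqrt c}(2\pi cy)^{a+1/2}K_{it}(2\pi cy)\,d^\times y.$$
By (A) and the bound $K_{it}(x)\ll e^{-|t|}K_\theta(x/2)$, we always have $\Lambda_a(\sigma)\preceq N^{1/4}\ll X$. On constants the scalar is $\preceq N^{1/2}$, while $|\int\varphi|^2\ll\omega_g(N)^2\ll N^{2\theta-1}$. Using (6.1), the old forms and the constants contribute $\preceq X^2$ to $\sum_N\langle\Lambda_a\varphi^a,\varphi^a\rangle$.

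Suppose now that $M_\sigma=N$ and $\langle\varphi^a,\sigma\rangle\ne0$. Then $\sigma$ has parity $a$ and is $\iota$-invariant. Since $N$ is a square, $\lambda_\sigma(c)=0$ for $(c,N)>1$. So the integrand of $\Lambda_a(\sigma)$ is a multiple of $(y\partial_x)^a\sigma(iy)$, and it is invariant under $y\mapsto1/(Ny)$. Hence
$$\Lambda_a(\sigma)=\tfrac12L(\tfrac12,\sigma)\int_0^\infty x^{a+1/2}K_{it}(x)\,d^\times x\gg L(\tfrac12,\sigma)e^{-1.6|t|}\ge0.$$
Thus (6.2) will follow from
$$\sum_{N\in\mathcal N}|\langle\Lambda_a\varphi_N^a,\varphi_N^a\rangle|\preceq X^2.\tag{6.3}$$

*Proof of (6.3).* Lift all functions to $\mathrm{PSL}_2(\mathbb R)$. Convolution with $k_x$ then becomes an average of right translations by elements $\gamma$. By (2.1), we must bound integrals
$$C_N(n,\gamma)=\int\big(g_{1,[N]}\,g_2\big)_{[n]}(u\gamma)\ \big(g_{3,[N]}\,g_4\big)(u)\,du,\qquad g_i\in\{g,\bar g\},\quad(n,N)=1.$$
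Regroup the four factors by putting
$$h_1(u)=g_{1,[n]}(u\gamma)g_3(u),\qquad h_2(u)=g_{2,[n]}(u\gamma)g_4(u).$$
These are bounded functions of level $n$ that do not depend on $N$, and
$$C_N(n,\gamma)=\int(P_Nh_1)\,h_2.$$
The means of $h_1$ and $h_2$ are $O(|\omega_g(n)|)$.

The rest of the spectrum of $\Gamma_0(n)\backslash\mathrm{PSL}_2(\mathbb R)$ consists of cuspidal and unitary Eisenstein representations $\pi$. For these, $\omega_\pi(\nu^2)\ll(1+|\lambda_\pi(\nu)|^2)/\nu$. So (A) gives
$$\sum_{N\in\mathcal N,\ (N,n)=1}|\omega_\pi(N)|\ll\big(nX(1+|\mathcal C_\pi|)\big)^\varepsilon,$$
where $\mathcal C_\pi$ is the eigenvalue of the Casimir operator $\mathcal C$. The derivatives of $g$ are bounded, so $\|\mathcal Ch_1\|\ll\|\gamma\|^4$. By Cauchy–Schwarz and Hölder's inequality,
$$\sum_{N\in\mathcal N,\ (N,n)=1}|C_N(n,\gamma)|\ll(nX\|\gamma\|)^\varepsilon+X^2\omega_g(n)^2.$$

Finally, $\int k_x(\gamma)\|\gamma\|^\varepsilon d\gamma\ll x^{-\varepsilon}e^{-x/2}$ and $\sqrt N\le4X^2$. So the left side of (6.3) is
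$$\preceq\sum_{c\ge1}c^\varepsilon \exp\Big(-\frac c{4X^2}\Big)\sum_{e^2\mid c}\frac{1+X^2\omega_g(c/e^2)^2}{e^2}\preceq X^2.$$
In the last step we used $\sum_{n\le Y}\omega_g(n)^2\ll Y^\varepsilon$, which follows from (2.1) and (A). ∎

## 7. Proof of Theorems 1 and 2

**The period.** Write
$$f(z)=\sum_{n\ne0}\frac{\lambda_f(|n|)}{\sqrt{|n|}}W_f(ny)e(nx),$$
where $W_f$ is the standard Whittaker function of weight $k_f$. By Rankin–Selberg theory and (A), $\|f\|\preceq1$.

The functional $W\mapsto\int_{\mathbb R^\times}W_fW|y|^{-1/2}d^\times y$ is continuous on the smooth vectors of the archimedean Kirillov model of $g$. It is nonzero, since that model contains $C_c^\infty(\mathbb R^\times)$. So it is nonzero on some weight vector $W_g$, and this fixes $k_g$. The integral is continuous in the archimedean parameter of $f$. By compactness, finitely many values of $k_g$ suffice to make its modulus $\gg1$ for all $f$ under consideration.

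Take $\kappa=k_f-k_g$ and $F=g\,\mathsf E$. Unfolding gives
$$\langle f,F\rangle=\frac{3\sqrt q}{\pi\psi(q)}\,L(\tfrac12,f\otimes g)\int_{\mathbb R^\times}W_fW_g|y|^{-1/2}d^\times y.$$
Hence
$$L(\tfrac12,f\otimes g)\preceq\sqrt q\,|\langle F,f\rangle|.\tag{7.1}$$
Define $X$ by
$$X^{3+\alpha}=q^{(1-\theta)/4}.$$
Then $q^\theta\le X^{8/3}$. We will show that $|\langle F,f\rangle|^2\preceq1/X$.

**Making $F$ square-integrable.** If $g$ is cuspidal, put $F'=F$. If $g$ is Eisenstein, choose a prime $\ell\asymp X^{1/10}$ with $\ell\nmid q$, and put
$$S=T_\ell/\sqrt\ell,\qquad \mu_1=1+\chi(\ell)/\ell,\qquad\mu_2=\chi(\ell)+1/\ell.$$

At each cusp, $F$ equals the product of the constant terms of $g$ and $\mathsf E$, up to rapid decay. As a function on $\mathrm{GL}_2(\mathbb Q_\ell)$, this product is a combination of $v$-derivatives, of order at most $2$ and taken at $v=1$, of spherical sections. These sections have $T_\ell$-eigenvalue $\ell^{v-1/2}+\chi(\ell)\ell^{1/2-v}$ or $\chi(\ell)\ell^{v-1/2}+\ell^{1/2-v}$. Hence $(S-\mu_1)^3(S-\mu_2)^3F$ decays rapidly.

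Since $|\mu_i|\asymp1$, there is a polynomial $\mathcal Q$ of degree at most $5$, with bounded coefficients, such that $(x-\mu_1)^3(x-\mu_2)^3$ divides $1-x^{30}\mathcal Q(x)$. Put
$$F'=(1-S^{30}\mathcal Q(S))F.$$
Then $F'$ is square-integrable. Also $\langle F',f\rangle=(1+o(1))\langle F,f\rangle$, because $\lambda_f(\ell)/\sqrt\ell=o(1)$.

Let $n$ be a product of at most four primes from $\mathcal L$. We claim that in both cases
$$\langle T_nF',F'\rangle\preceq\sum_{e^2\mid n}I(n/e^2)+X^{-1}.\tag{7.2}$$
For cuspidal $g$ this follows at once from (2.1). For Eisenstein $g$, use $T_\ell^*=\bar\chi(\ell)T_\ell$ and the Hecke relations. The additional terms are $O(\ell^{-i/2}I(\ell^jn/e^2))$, with $30\le i\le70$ and $0\le j\le i$. Their levels are $O(X^{11})$ and hence admissible. By Propositions 9 and 10, each such term is
$$\preceq\ell^{-i/2}\big(1+(\ell^iX^4)^{3/8}X^{-13/6}\big)\ll X^{-3/2}+X^{-3/8-2/3}\ll X^{-1}.$$
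This proves (7.2).

**Amplification.** We use the amplifier of [DFI2]. We have $\lambda_f(\nu)^2-\lambda_f(\nu^2)=\chi(\nu)$. So for some $j\in\{1,2\}$, the bound $|\lambda_f(\nu^j)|\ge\frac12$ holds for at least half of the $\nu\in\mathcal L$. Choose $|x_\nu|=1$ with $x_\nu\lambda_f(\nu^j)\ge0$. Cauchy–Schwarz, the Hecke relations and (7.2) give
$$X^2|\langle F,f\rangle|^2\preceq\Big\|\sum_{\nu\in\mathcal L}x_\nu T_{\nu^j}F'\Big\|^2\preceq X+\sum_{\nu}\sum_{i=0}^2I(\nu^{2i})+\sum_{\nu_1\ne\nu_2}I(\nu_1\nu_2)+\sum_{N\in\mathcal N}I(N).$$

We bound the three sums using Propositions 9 and 10. Note that $q^{-(1-\theta)/8}=X^{-(3+\alpha)/2}$ and $\sum_{\nu\in\mathcal L}\beta(\nu)\preceq X^{1/2}$.

- We have $I(\nu^{2i})\preceq1+X^{3/2}X^{-(3+\alpha)/2}\ll1$. So the first sum is $\preceq X$.
- We have $I(\nu_1\nu_2)\preceq\beta(\nu_1\nu_2)+X^{1/2+1/3}X^{-(3+\alpha)/2}\ll\beta(\nu_1\nu_2)+X^{-1}$. So the second sum is $\preceq X$.
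- By Cauchy–Schwarz, $\sum_{N\in\mathcal N}Z(N)^{1/2}\preceq X^{2+\alpha/2}$. So the third sum is $\preceq X+X^{2+\alpha/2}X^{1/2}X^{-(3+\alpha)/2}\ll X$.

Thus $|\langle F,f\rangle|^2\preceq1/X$. By (7.1), the bound (1.1) holds with
$$\delta=\frac{1-\theta}{8(3+\alpha)}.$$
For $\alpha=2/3$ this is $3(1-\theta)/88$, and for $\alpha=4/3$ it is $3(1-\theta)/104$. This proves Theorems 1 and 2. ∎
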